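\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
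\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat{\mu}}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The Kaplan--Yorke formula for parabolic equations]{The Kaplan--Yorke formula for typical periodic parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a typical time-periodic reaction--diffusion system, every ergodic hyperbolic SRB measure is exact dimensional, with dimension given by the Kaplan--Yorke formula. The same holds for analytic parabolic equations, including the two-dimensional Navier--Stokes equations, driven by a typical periodic pointwise kick. The systems are deterministic, and only the pointwise nonlinearity is perturbed. This settles the Kaplan--Yorke conjecture for hyperbolic SRB measures of these infinite-dimensional systems.
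\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a smooth map of a Hilbert space with compact derivatives, and let $\mu$ be a compactly supported ergodic measure with Lyapunov exponents $\lambda_1 \ge \lambda_2 \ge \cdots$. The \emph{Lyapunov dimension} of $\mu$ is
\begin{equation} \label{eq:KY}
  \diml(\mu) = k + \frac{\lambda_1 + \cdots + \lambda_k}{|\lambda_{k+1}|},
\end{equation}
where $k \ge 0$ is the largest integer with $\lambda_1 + \cdots + \lambda_k \ge 0$. The fraction is zero if $\lambda_{k+1} = -\infty$. This number bounds the dimension of $\mu$ from above; see Ledrappier \cite{Ledrappier} and Thieullen \cite{Thieullen}. Constantin and Foias \cite{CF} proved a bound of the same form for attractors of the Navier--Stokes equations.

The Kaplan--Yorke conjecture \cite{KY, FKYY, ER} asserts that for a typical system the bound is attained when $\mu$ is an SRB measure. Exceptional systems exist \cite{KMY}. Equality is known for surface diffeomorphisms (Young \cite{Young}), for random diffeomorphisms (Ledrappier and Young \cite{LY}), and for special families such as those of Gr\"oger and Hunt \cite{GH}. Its linear counterpart, for typical self-affine sets and measures, is due to Falconer \cite{Falconer} and to Jordan, Pollicott, and Simon \cite{JPS}.

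Since the experiments of Farmer \cite{Farmer}, formula \eqref{eq:KY} has been widely used to estimate dimensions in infinite-dimensional systems. For parabolic equations, SRB measures have been constructed in \cite{LWY, LLL} and characterized by the entropy formula in \cite{BY}. We know of no earlier theorem giving equality in \eqref{eq:KY} for typical deterministic equations. In Theorem \ref{thm:main}, we prove it for every hyperbolic SRB measure of
\begin{equation} \label{eq:RD}
  \partial_t u = \nu \Delta u + g(t,x,u), \qquad u(t,x) \in \R^N,
\end{equation}
on a torus, for almost every smooth $g$ that is periodic in $t$. The theorem also covers periodically kicked equations; see Example \ref{ex:NS}. No domination, spectral gap, or inertial manifold is assumed.

As in \cite{Falconer, JPS}, we sort pairs of orbits by the time at which their pasts separate, and use singular values to bound the probability that a pair ends up close together. There are two main obstacles. First, $g$ is a function of only $d+N+1$ variables, while the attractor may have arbitrarily large dimension. In Lemma \ref{thm:control}, we use unique continuation to show that $g$ can still steer one step of one orbit while leaving many other steps unchanged. Second, SRB measures need not vary continuously with $g$. We therefore make the probabilistic estimate, Theorem \ref{thm:transversality}, for finite families of orbit segments that are defined without reference to a measure. The entropy formula forces an SRB measure to be spread almost evenly over such a family.

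The idea of perturbing at a single point of an orbit, after passing to finitely many approximate orbits, goes back to Kaloshin and Hunt \cite{KH}. Combining Taylor approximation with B\'ezout's theorem is a device of Yomdin \cite{Yomdin}.

\section{Setting and preliminaries}

Let $\T = \R/\Z$, and let $H$ be the $L^2$-Sobolev space of maps $\T^d \to \R^N$ of a fixed integer order greater than $d/2$. Its norm is $\|\cdot\|$, and $B_R$ is its closed ball of radius $R$ about the origin. We consider two models. Each has a torus $\DD$, and assigns a map $F_g \colon H \to H$ to every $g \in C_b^\infty(\DD \times \R^N, \R^N)$. The subscript $b$ means that $g$ and all its derivatives are bounded.

\begin{itemize}
\item[(R)] Here $\DD = \T \times \T^d$, $\nu > 0$ is fixed, and $F_g$ is the map from time $0$ to time $1$ of \eqref{eq:RD}. The \emph{profile} $\bar u \colon \DD \to \R^N$ of $u \in H$ is the solution with initial value $u$, restricted to $0 \le t < 1$.
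\item[(K)] Here $\DD = \T^d$, $F_g(u) = S(u + g(\cdot,u))$, and the profile is $\bar u = u$. The fixed map $S \colon H \to H$ is $C^\infty$, with derivatives bounded on bounded sets. For each bounded set $B$, we assume that there is $C$ such that, for all $u \in B$, the function $S(u)$ has a holomorphic extension to $\{ |\operatorname{Im} x| < 1/C \}$ bounded by $C$, and $\|DS(u)e\| \le C\|e\|_{L^2}$ for all $e \in H$.
\end{itemize}

The following facts are immediate in (K) and are standard parabolic regularity in (R); see \cite{Henry}. For every $K$ there is $K'$ such that $(g,u) \mapsto F_g(u)$ is $C^K$ on $C_b^{K'} \times H$, with derivatives bounded on bounded sets. If $g$ and $u$ range over bounded sets, then the profiles are uniformly bounded, the points $F_g(u)$ are bounded in every Sobolev norm, and
\begin{equation} \label{eq:smoothing}
  \|DF_g(u)e\| \le C\|e\|_{L^2}.
\end{equation}
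In particular, the singular values $\alpha_1 \ge \alpha_2 \ge \cdots$ of $DF_g(u)$ tend to zero uniformly.

We next specify what ``typical'' means. Fix a smooth $\psi \ge 0$ on $\R^{\dim \DD + N}$, supported in the open cube $(-1,1)^{\dim \DD + N}$, whose integer translates sum to $1$. For $k \ge 1$, let $c$ range over the grid of mesh $2^{-k}$ in $\DD \times \R^N$, and put $\psi_{k,c} = \psi(2^k(\cdot - c))$. Fix any $g_0 \in C_b^\infty$ and $\kappa > 0$, and set
\begin{equation} \label{eq:probe}
  g_\omega = g_0 + \kappa \sum_{k \ge 1} e^{-k^2} \sum_c \omega_{k,c} \psi_{k,c}, \qquad F_\omega = F_{g_\omega}.
\end{equation}
The vectors $\omega_{k,c}$ are independent and uniformly distributed in $[-1,1]^N$. We denote their joint law by $\Prob$. The functions $g_\omega$ form a bounded subset of $C_b^\infty$. Our result holds for every $g_0$ and $\Prob$-almost every $\omega$, in the spirit of prevalence \cite{HSY}.

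Fix $R \in \N$. Let $\AAA_\omega$ be the set of points lying on complete $F_\omega$-orbits contained in $B_R$. Let $L \ge 2$ be a common Lipschitz constant of the maps $F_\omega$ on $B_R$, and let $R'$ bound all profiles of points of $B_{R+1}$. Let $\II_n$ be the set of scalar coordinates of those $\omega_{k,c}$ for which $k \le n^{2/3}$ and $\spt \psi_{k,c}$ meets $\DD \times \{ |y| \le R'+1 \}$. Then $\# \II_n = e^{o(n)}$. The other coordinates change $F_\omega$ by $o(e^{-An})$ in $C^1(B_{R+1})$, for every $A$. We write $\partial$ for the derivative with respect to the coordinates in $\II_n$, and give $\R^{\II_n}$ the Euclidean norm. Finally, put
\begin{equation*}
  \eta_n = e^{-(\log n)^{3/2}}, \qquad \ell_n = \lceil (\log n)^{5/4} \rceil.
\end{equation*}
Note that $L^{\ell_n} \eta_n = o(n^{-3})$.

A constant $C$ depends only on the model, on $g_0$, $\kappa$, $R$, and on the integers $p$, $\bar q$ introduced later. In particular, it never depends on $\eps$. The bounds implicit in $O(\cdot)$ and $o(\cdot)$ may depend on all fixed quantities, but they are uniform in $\omega$ and in the points considered.

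Let $F = F_\omega$, and let $\mu$ be an ergodic $F$-invariant probability measure with compact support in $B_R$. Its natural extension $\hmu$ is a measure on complete orbits $\bu = (u_j)_{j \in \Z}$, invariant under the shift $\sigma$. The exponents are defined by
\begin{equation*}
  \lambda_1 + \cdots + \lambda_k = \lim_{n \to \infty} \tfrac1n \log \|{\wedge^k} DF^n(u)\|
\end{equation*}
for $\mu$-almost every $u$. We call $\mu$ a \emph{hyperbolic SRB measure} if $\lambda_p > 0 > \lambda_{p+1}$ for some $p \ge 1$ and its entropy is $h = \lambda_1 + \cdots + \lambda_p$. When $F$ and its derivatives are injective, a hyperbolic measure with a positive exponent satisfies this entropy formula if and only if it has absolutely continuous conditional measures on unstable manifolds \cite[Theorems 1 and 2]{BY}. By backward uniqueness, this always applies in (R).

We use the multiplicative ergodic theorem for compact operators over an invertible base; see \cite{Ruelle} and \cite[Theorem 2.10]{GTQ}. Each finite exponent has a finite-dimensional equivariant Oseledets space on which the cocycle is invertible. Every finite sum of the leading spaces has an equivariant closed complement, and the associated projections are tempered. For a hyperbolic SRB measure, write $H = E^+ \oplus E^-$ with $\dim E^+ = p$. Let $Q_j$ be the projection onto $E^-$ along $E^+$ at $\sigma^j \bu$. If $0 < \chi < \min\{ \lambda_p, -\lambda_{p+1} \}$ and $\eps > 0$, then for almost every $\bu$, all large $n$, and all $-n \le i \le j \le 0$, we have the usual tempered estimates
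\begin{equation} \label{eq:dichotomy}
\begin{split}
  \|DF^{j-i}(u_i) Q_i\| &\le e^{\eps n/4} e^{-\chi(j-i)}, \\
  \|(DF^{j-i}(u_i)|_{E^+})^{-1} (I - Q_j)\| &\le e^{\eps n/4}.
\end{split}
\end{equation}
If $\lambda_{p+\bar q} > -\infty$, let $E \subset E^-$ be the sum of the Oseledets spaces of $\lambda_{p+1}, \ldots, \lambda_{p+\bar q}$. Let $\Pi_j$ be the equivariant projection onto $E$ at $\sigma^j \bu$. For almost every $\bu$ and all large $n$,
\begin{equation} \label{eq:singular}
  \alpha_i\bigl( DF^m(u_{-m})|_E \bigr) \ge e^{m\lambda_{p+i} - \eps n}, \qquad 1 \le m \le n, \quad 1 \le i \le \bar q.
\end{equation}

For a compact operator $A$, put
\begin{equation*}
  \Psi(A) = \prod_i \max\{ 1, 24\alpha_i(A) \} = \max_{k \ge 0} 24^k \|{\wedge^k} A\|.
\end{equation*}
The set $A(B_1)$ can be covered by at most $\Psi(A)$ balls of radius $\frac14$. To see this, discard the semi-axes of length at most $\frac18$, and bound the size of a $\frac18$-separated subset of the remaining ellipsoid by comparing volumes. The next lemma is a form of the covering argument in \cite{MalletParet, Thieullen}.

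\begin{lemma} \label{thm:cover}
For $T \in \N$ and $\tau \in \R$, there is a constant $C_* = C_*(T,\tau,R) \ge 1$ with the following property. Let $n \in T\N$. Consider a family of segments $(u_0,\ldots,u_n)$ in $B_R$, each an orbit segment of some $F_\omega$, where these maps differ by at most $\Delta$ on $B_R$. Suppose that the initial points form a set of diameter at most $\varrho$, that $C_* \Delta \le \varrho e^{\tau j} \le 1/C_*$ for $0 \le j \le n$, and that every segment satisfies
\begin{equation} \label{eq:product}
  \prod_{0 \le j < n/T} \Psi\bigl( e^{-\tau T} DF_\omega^T(u_{jT}) \bigr) \le M.
\end{equation}
Then the family splits into at most $M$ subfamilies, in each of which the $j$th points have diameter at most $C_* \varrho e^{\tau j}$ for all $j$.
\end{lemma}

\begin{proof}
Put $\varrho_j = \varrho e^{\tau j}$. Suppose that the $j$th points of a subfamily have diameter at most $\varrho_j$, where $T \mid j$. Choose a member $\bu^*$ that minimizes the number of balls of radius $\frac14$ needed to cover $A(B_1)$, where $A = e^{-\tau T} DF_{\omega^*}^T(u_j^*)$. For every other member,
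\begin{equation*}
  u_{j+T} - u^*_{j+T} = e^{\tau T} A (u_j - u_j^*) + O(\varrho_j^2 + \Delta).
\end{equation*}
The error is at most $\varrho_{j+T}/4$ if $C_*$ is large. Thus the subfamily splits into parts whose $(j+T)$th points have diameter at most $\varrho_{j+T}$. The number of parts is at most the corresponding factor of \eqref{eq:product} for every member.

Repeating this gives a tree in which the product of the branching numbers along any branch is at most $M$. The reciprocals of these products sum to at most one over the leaves, so there are at most $M$ leaves. The Lipschitz bound handles the times not divisible by $T$.
\end{proof}

Put $\Theta(\tau) = \sum_i (\lambda_i - \tau)^+$. By \eqref{eq:smoothing}, we have $\|{\wedge^k}(e^{-\tau} DF)\| \le 24^{-k}$ on $B_R$ for all large $k$. Thus only boundedly many $k$ matter in $\Psi(e^{-\tau T} DF^T)$, and $\frac1T \log \Psi(e^{-\tau T} DF^T) \to \Theta(\tau)$ in $L^1(\mu)$. Apply the ergodic theorem to $\sigma^{\pm T}$. For any $\eps > 0$ and all sufficiently large $T$, we find a set of orbits, of measure as close to one as we wish, on which
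\begin{equation} \label{eq:birkhoff}
  \prod_j \Psi\bigl( e^{-\tau T} DF^T(u_{jT}) \bigr) \le e^{n(\Theta(\tau) + \eps)}
\end{equation}
for all large $n \in T\N$. The product may be taken over either $-n/T \le j < 0$ or $0 \le j < n/T$.

For a partition $\PP$ of $\spt\mu$, let $\PP_i^j(\bu)$ be the set of orbits that visit the same atoms as $\bu$ at the times $i,\ldots,j$. Part (3) below follows Ornstein and Weiss \cite{OW}.

\begin{lemma} \label{thm:partition}
Let $\mu$ be a hyperbolic SRB measure and $0 < \eps < h$. There is a finite partition $\PP$ such that, for almost every $\bu$ and all large $n$:
\begin{enumerate}
\item if $|j| \le n$, then every point of $\spt\mu$ within $3n^{-3}$ of $u_j$ lies in the atom of $u_j$;
\item $\hmu(\PP_{-n}^n(\bu)) \le e^{-2nh + 2\eps n}$, and $\hmu(\PP_{-m}^{-1}(\bu)) \le e^{-mh + 2\eps n}$ for $1 \le m \le n$;
\item $\|u_j - u_0\| > \eta_n$ for $0 < |j| \le n$.
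\end{enumerate}
\end{lemma}

\begin{proof}
Let $\PP$ be generated by a finite cover of $\spt\mu$ by balls, so small that the entropy $h'$ of $\PP$ exceeds $h - \eps$. By differentiation of monotone functions, we may choose the radii so that the $t$-neighbourhoods of the bounding spheres have measure $O(t)$. By the Borel--Cantelli lemma, the distance from $u_j$ to these spheres is at least $c(\bu)/(1+j^2)$ for some $c(\bu) > 0$. This gives (1). Part (2) follows from the Shannon--McMillan--Breiman theorem, in its two-sided form \cite{Lindenstrauss} and for $\sigma^{-1}$.

Let $\ell = \ell_n$. If (3) fails at $j$, then $\|u_{j+i} - u_i\| \le n^{-3}$ for $0 \le i < \ell$. By (1), the itinerary on $[0,\ell)$ repeats on $[j,j+\ell)$. For $j < 0$, it is therefore determined by $j$ and the itinerary at negative times. For $j > 0$, it is determined by $j$ and the itinerary at times $\ge \ell$.

By the chain rule and the ergodic theorem, the conditional probability of the itinerary on $[0,\ell)$, given either of these, is almost surely at most $e^{-\ell h'/2}$ for large $\ell$. The event that this bound holds and a repetition occurs has probability at most $2ne^{-\ell h'/2}$. This is summable in $n$.
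\end{proof}

\section{Unique continuation and control}

We first show that distinct points of $\AAA_\omega$ have profiles that differ almost everywhere, with a quantitative bound. In (R), we use logarithmic convexity and the frequency function of Poon \cite{Poon}; compare \cite{EFV, Kukavica}.

\begin{lemma} \label{thm:sublevel}
If $n$ is large, $u,v \in \AAA_\omega$, and $\|u-v\| \ge \eta_n$, then the subset of $\DD$ on which $|\bar u - \bar v| \le e^{-n^{1/5}}$ has Lebesgue measure at most $n^{-2}$.
\end{lemma}

\begin{proof}
Put $\Gamma = (\log n)^{3/4}$, so that $\eta_n = e^{-\Gamma^2}$. The set $\AAA_\omega$ is bounded in every Sobolev norm. Interpolation therefore gives $\|u-v\|_{L^2} \ge e^{-C\Gamma^2}$.

\emph{Model (K).} Choose a component $w$ of $u-v$ and a point $x$ with $|w(x)| \ge e^{-C\Gamma^2}$. For a unit vector $e$, the function $t \mapsto w(x+te)$ is bounded and holomorphic in a fixed strip. Map the strip conformally to the unit disc, so that $[0,\sqrt d]$ goes to a segment $[0,r_0]$. After normalization we obtain a function $f$ with $|f| \le 1$ and $|f(0)| \ge e^{-C\Gamma^2}$.

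Fix $r_1 \in (r_0,1)$. By Jensen's formula, $f$ has at most $C\Gamma^2$ zeros $z_i$ in $\{ |z| \le r_1 \}$. Dividing by their Blaschke product and applying Harnack's inequality gives
\begin{equation*}
  |f(t)| \ge e^{-C\Gamma^2} \prod_i |t - z_i|, \qquad 0 \le t \le r_0.
\end{equation*}
By Cartan's lemma, the product is at least $n^{-C\Gamma^2}$ outside a set of length $Cn^{-3}$. Since $\Gamma^2 \log n = o(n^{1/5})$, integration in polar coordinates proves the claim.

\emph{Model (R).} We take $\nu = 1$; other values only change the constants. Let $w$ be the difference of the bounded complete solutions through $u$ and $v$. It is smooth, with bounded derivatives, and satisfies $|\partial_t w - \Delta w| \le M|w|$ for a fixed $M \ge 1$.

Suppose in general that $W' + AW = f$ in a Hilbert space, where $A \ge 0$ is self-adjoint and $\|f\| \le \beta(t)\|W\|$. The quotient $\NN = \langle AW,W \rangle / \|W\|^2$ satisfies
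\begin{equation} \label{eq:quotient}
  \bigl| (\log \|W\|^2)' + 2\NN \bigr| \le 2\beta, \qquad \NN' \le \beta^2/2.
\end{equation}
The first inequality is immediate. For the second, put $X = AW - \NN W$ and note that $\NN' \|W\|^2 = -2\|X\|^2 + 2\langle X,f \rangle$. These inequalities also show that a nonzero $W$ never vanishes.

Apply \eqref{eq:quotient} to $w$ in $L^2(\T^d)$, with $A = -\Delta$. For $t \in [-1,0]$, we get $\|w(t)\|_{L^2} \ge e^{-C\Gamma^2}$. On the interval $[t - \NN(t)/M^2, t]$, the quotient is at least $\NN(t)/2$. Going backward over this interval therefore increases $\log \|w\|_{L^2}^2$ by at least $(\NN(t) - 2M)\NN(t)/M^2$. Since $w$ is bounded, we conclude that $\NN(t) \le C\Gamma$.

Now fix $(t,x) \in (0,1] \times \T^d$, and put
\begin{equation*}
  W(s,y) = w(t - \tau, x + \sqrt\tau y), \qquad \tau = e^{-s}, \quad s \ge 0, \quad y \in \R^d.
\end{equation*}
Let $\mathcal{G}$ be the probability measure with density proportional to $e^{-|y|^2/4}$, and let $J(\tau) = \int |W|^2 \, d\mathcal{G}$. We may apply \eqref{eq:quotient} in $L^2(\mathcal{G})$, with $A = -\Delta + \frac12 y \cdot \nabla$ and $\beta = Me^{-s}$. The periodization of $\mathcal{G}$ is comparable to Lebesgue measure. Hence the new quotient is at most $C\Gamma$ at $s = 0$, and therefore for all $s \ge 0$. It follows that
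\begin{equation} \label{eq:doubling}
  \Bigl| \frac{d \log J}{d \log \tau} \Bigr| \le C\Gamma, \qquad J(\tau) \ge e^{-C\Gamma^2} \tau^{C\Gamma}.
\end{equation}
Integration by parts gives
\begin{equation*}
  \int |y|^2 |W|^2 \, d\mathcal{G} \le \int \bigl( 16|\nabla W|^2 + 4d|W|^2 \bigr) \, d\mathcal{G} \le C\Gamma J(\tau).
\end{equation*}
Thus half of the mass of $|W|^2 \mathcal{G}$ lies in a ball about the origin of radius $Y = C\sqrt\Gamma$. In particular, $|W(s,y_0)|^2 \ge J(\tau)/2$ for some $|y_0| \le Y$.

Consider a box $(t - \varrho^2, t] \times (x + [-\frac\varrho2, \frac\varrho2)^d)$ with $\varrho \le 1$, and take $\tau = (\varrho/8Y)^2$. The cylinder
\begin{equation*}
  \{ (t',x') : |t' - (t-\tau)| \le \tau/2, \ |x' - (x + \sqrt\tau y_0)| \le \sqrt\tau \}
\end{equation*}
lies in the box. By \eqref{eq:doubling} and $Y^2 \le C\Gamma$, the mean of $|w|^2$ over this cylinder is at most $e^{C\Gamma} J(\tau)$. The interior H\"older estimate for $|\partial_t w - \Delta w| \le M|w|$ now shows that $|w| \ge \sqrt{J(\tau)}/2$ on a concentric cylinder of parabolic radius $e^{-C\Gamma}\sqrt\tau$.

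Divide $(0,1] \times \T^d$ successively into boxes with $\varrho = K^{-j}$, where $K$ is an integer of size $e^{C\Gamma}$ and $C$ is large enough. We have shown that every box of generation $j$ contains a box of generation $j+1$ on which $|w| \ge e^{-C\Gamma^2(j+1)}$. Hence the set where $|w| < e^{-C\Gamma^2 j}$ has measure at most $(1 - K^{-d-2})^j$. Take $j = \lceil 2K^{d+2} \log n \rceil$. Then this measure is at most $n^{-2}$, and $\Gamma^2 j = n^{o(1)}$, as required.
\end{proof}

\begin{lemma} \label{thm:control}
Let $n$ be large, let $v \in \AAA_\omega$, and let $u^1, u^2, \ldots$ be at most $2n$ points of $\AAA_\omega$, each at distance at least $\eta_n$ from $v$. Then there is a linear map $V \colon H \to \R^{\II_n}$ such that
\begin{equation*}
  \|V\| \le e^{o(n)}, \qquad \partial F_\omega(u^i) V = 0 \text{ for all } i, \qquad \|\partial F_\omega(v) V - DF_\omega(v)\| = o(1).
\end{equation*}
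\end{lemma}

\begin{proof}
The derivative of $F_g(u)$ with respect to $g$, in a direction $\varphi$, has the form $\MM_u[\varphi(\cdot,\bar u)]$. In (K), we have $\MM_u = DS(u + g(\cdot,u))$. In (R), we have $\MM_u f = \int_0^1 \UU(1,t) f(t) \, dt$, where $\UU$ is the evolution operator of the linearized equation. These operators are uniformly bounded from $L^2(\DD)$ to $H$, provided that in (R) we restrict to functions vanishing for $t > \frac45$.

For $e \in H$, we can write $DF_\omega(v)e = \MM_v \tilde e$. In (K), take $\tilde e = e + D_y g_\omega(\cdot,v)e$. In (R), take $\tilde e(t) = \zeta(t)\, \UU(t,0)e$, where $\zeta$ is a fixed smooth function with integral one and support in $[\frac14,\frac34]$. In both cases $\tilde e$ is linear in $e$, and a H\"older norm of $\tilde e$ is at most $C\|e\|$.

Let $k = \lceil n^{1/4} \rceil$. Consider the grid points $c = (X_c,y_c) \in \DD \times \R^N$ for which $\spt \psi_{k,c}$ meets the graph of $\bar v$ and misses the graphs of all the $\bar u^i$. Define the $(k,c)$ entry of $Ve$ to be $\kappa^{-1} e^{k^2} \tilde e(X_c)$ for these $c$, and let all other entries be zero. Then $\|V\| \le e^{o(n)}$. The corresponding variation of $g_\omega$ is
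\begin{equation*}
  \varphi = \sum_c \tilde e(X_c) \psi_{k,c},
\end{equation*}
summed over the selected points. It vanishes on the graph of every $\bar u^i$, which proves the second claim. In (R), it also vanishes unless $\frac15 < t < \frac45$.

By Lemma \ref{thm:sublevel}, outside a set of $X \in \DD$ of measure at most $2/n$, we have $|\bar v(X) - \bar u^i(X)| > e^{-n^{1/5}}$ for all $i$. The profiles are uniformly Lipschitz, and $2^{-k} = o(e^{-n^{1/5}})$. For such $X$, every $c$ with $\psi_{k,c}(X,\bar v(X)) \ne 0$ and $\tilde e(X_c) \ne 0$ is therefore selected. This gives $|\varphi(X,\bar v(X)) - \tilde e(X)| = o(1)\|e\|$. On the remaining set, the difference is at most $C\|e\|$. Its $L^2$-norm is thus $o(1)\|e\|$, and applying $\MM_v$ proves the last claim.
\end{proof}

\section{Transversality} \label{sec:transversality}

No invariant measure appears in this section. Fix an orthonormal basis of $H$. A \emph{choice of data} consists of integers $R, p, T \ge 1$ and $\bar q \ge 0$, positive rationals $\chi, \eps, \gamma, h_0$ with $\eps < \chi/10$, and the map $P \colon H \to \R^p$ given by some $p$ of the coordinates. There are countably many choices. Fix one, let $n \in T\N$ be large, and put
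\begin{equation*}
  r = e^{-\chi n}, \qquad \delta = e^{-3\eps n}, \qquad \rho_j = e^{-\chi(n+j)} \quad (-n \le j \le 0).
\end{equation*}
Thus $\rho_{-n} = 1$ and $\rho_0 = r$.

Divide $[-1,1]$ into $\lceil e^{4\eps n} \rceil$ equal intervals. A \emph{cell} $\CC$ is the set of parameters obtained by prescribing one of these intervals for each coordinate in $\II_n$. The maps $F_\omega$, $\omega \in \CC$, differ by $O(e^{-4\eps n})$ in $C^1(B_{R+1})$.

A segment $\ba = (a_{-n},\ldots,a_0)$ is \emph{admissible} for $\CC$ if it is part of a complete orbit in $B_R$ of some $F_\omega$, $\omega \in \CC$, and the following two conditions hold.
\begin{itemize}
\item[(A1)] $\prod_{-n/T \le j < 0} \Psi(DF_\omega^T(a_{jT})) \le e^{nh_0}$.
\item[(A2)] There is a projection $Q$ with $\|Q\| \le e^{\eps n}$ such that the operator
\begin{equation*}
  \LL\zeta = \bigl( (\zeta_{j+1} - DF_\omega(a_j)\zeta_j)_{-n \le j < 0}, \, P\zeta_0, \, Q\zeta_{-n} \bigr)
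\end{equation*}
is a bijection $H^{n+1} \to H^n \times \R^p \times QH$, and $\|\LL^{-1}\| \le e^{\eps n}$ in both the maximum norm and the weighted maximum norm.
\end{itemize}
In the weighted norm, an entry with index $j$ is divided by $\rho_j$. The last two entries of $\LL\zeta$ have indices $0$ and $-n$, respectively.

For each cell, fix a maximal $\delta$-separated set $\YY$ of admissible segments in the maximum norm. For each member of $\YY$, fix a parameter and a projection as above.

Let $1 \le m \le n$ and $\ba, \bb, \bb' \in \YY$. In the following definitions, ``most $j$'' means all but at most $\gamma n$ of the integers $j \in [-m,-1]$.
\begin{itemize}
\item We write $\bb \sim_m \bb'$ if $\|b_j - b'_j\| \le n^{-3}$ for most $j$.
\item The segment $\bb$ is \emph{$m$-light} if $\#\{ \bb' : \bb' \sim_m \bb \} \le e^{-mh_0 + 6\eps n} \,\#\YY$.
\item The segment $\bb$ is \emph{$m$-tied} to $\ba$ if $\min_i \|b_j - a_i\| \le 2\eta_n$ for most $j$.
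\end{itemize}
Let $\TT_m$ be the set of triples $(\ba,\bb,\xi)$ in which $\bb$ is $m$-light and $m$-tied to $\ba$, and $\xi \in \frac rp \Z^p$ is within $2\delta$ of both $Pa_0$ and $Pb_0$.

\begin{lemma} \label{thm:count}
We have $\#\YY \le e^{nh_0 + C\eps n}$ and $\#\TT_m \le e^{(2n-m)h_0 + C\eps n} r^{-p}$.
\end{lemma}

\begin{proof}
Let $C_* = C_*(T,0,R)$. All the sets $\AAA_\omega$ lie in one compact set, which we cover by finitely many sets of a small fixed diameter. Apply Lemma \ref{thm:cover}, with block length $1$ and $\tau = -1$, to the $3\eps n + O(1)$ steps preceding time $-n$. Each factor in \eqref{eq:product} is at most $C$. Hence the initial points of admissible segments are covered by $e^{C\eps n}$ sets of diameter $\delta/C_*$. A second application, with block length $T$ and $\tau = 0$, proves the first claim by (A1).

Fix $\ba$, and split $[-m,-1]$ into at most $n/\ell_n + 1$ blocks of length at most $\ell_n$. Suppose $\bb$ is $m$-tied to $\ba$. In each block, record the first $j$, if there is one, for which $\|b_j - a_i\| \le 2\eta_n$ for some $i$, and record one such $i$. The number of possible records is at most $(\ell_n(n+1)+1)^{n/\ell_n+1} = e^{o(n)}$.

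Two segments with the same record stay within $L^{\ell_n}(4\eta_n + O(e^{-4\eps n})) \le n^{-3}$ of each other from a recorded time to the end of its block. At most $\gamma n$ times are left over. The two segments are therefore related by $\sim_m$. It follows that at most $e^{o(n)} e^{-mh_0 + 6\eps n} \,\#\YY$ segments are both $m$-light and $m$-tied to $\ba$. Finally, there are at most $r^{-p}$ choices of $\xi$.
\end{proof}

\begin{lemma} \label{thm:continuation}
Let $\ba \in \YY$, $|\xi - Pa_0| \le 2\delta$, and $\omega \in \CC$. There is a unique segment $z = z(\ba,\xi,\omega)$ within $e^{-3\eps n/2}$ of $\ba$ such that
\begin{equation} \label{eq:bvp}
  z_{j+1} = F_\omega(z_j), \qquad Pz_0 = \xi, \qquad Q(z_{-n} - a_{-n}) = 0.
\end{equation}
It has the following properties.
\begin{enumerate}
\item The linearization $\LL_z$ of \eqref{eq:bvp} satisfies $\|\LL_z^{-1}\| \le 2e^{\eps n}$ in both norms.
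\item For each fixed $k \ge 1$, we have $\|\partial^k z\| = O(e^{(2k-1)\eps n})$.
\item If $\bu$ is an $F_\omega$-orbit with $\|u_j - a_j\| \le \delta$ for $-n \le j \le 0$, and $|Pu_0 - \xi| \le 2r$, then $\|u_j - z_j\| \le 4e^{\eps n} \rho_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The segment $\ba$ solves \eqref{eq:bvp} with error $O(\delta)$. On the stated ball, the linearization differs from $\LL$ by $O(e^{-3\eps n/2})$ in both norms. Subtracting $\LL^{-1}$ applied to the error therefore defines a contraction of this ball. This gives existence, uniqueness, and (1).

Differentiating \eqref{eq:bvp} $k$ times expresses $\LL_z \partial^k z$ as a bounded number of terms. Each is a bounded multilinear expression in derivatives $\partial^{k_i} z$, with $k_i < k$ and $\sum_i k_i \le k$. Induction gives (2).

For (3), put $\zeta = \bu - z$. Then $\zeta_{j+1} = A_j \zeta_j$, where $A_j$ is the mean of $DF_\omega$ over the line segment from $z_j$ to $u_j$. The corresponding operator also satisfies the bounds in (1). Since $|P\zeta_0| \le 2\rho_0$ and $\|Q\zeta_{-n}\| \le e^{\eps n}\delta \le \rho_{-n}$, the weighted bound proves the claim.
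\end{proof}

For $(\ba,\bb,\xi) \in \TT_m$, $\omega \in \CC$, and $0 \le q \le \bar q$, put
\begin{align*}
  Z(\omega) &= z_0(\bb,\xi,\omega) - z_0(\ba,\xi,\omega), \\
  J_q(\ba,\bb,\xi,\omega) &= \mathbf{1}_{\{ \|Z(\omega)\| \le e^{2\eps n} r \}} \|{\wedge^q} \partial Z(\omega)\|.
\end{align*}
Here the norm of the zeroth exterior power is $1$.

\begin{theorem} \label{thm:transversality}
For $\Prob$-almost every $\omega$, the following holds for every choice of data and all sufficiently large $n \in T\N$. If the sets $\TT_m$ are formed in the cell containing $\omega$, then
\begin{equation} \label{eq:transversality}
  \sum_{(\ba,\bb,\xi) \in \TT_m} J_q(\ba,\bb,\xi,\omega) \le e^{(2n-m)h_0 + C\eps n} r^{q-p}
\end{equation}
for all $1 \le m \le n$ and $0 \le q \le \bar q$.
\end{theorem}

\begin{proof}
We claim that, for each triple, the conditional expectation of $J_q$ on $\CC$ is at most $e^{C\eps n} r^q$. This is trivial for $q = 0$. For $q \ge 1$, we have $\|{\wedge^q} \partial Z\| \le \sum_I \|{\wedge^q} \partial_I Z\|$, where $I$ ranges over the $e^{o(n)}$ subsets of $\II_n$ of size $q$. Fix $I$ and all coordinates outside $I$. The remaining coordinates are uniformly distributed in a cube with side comparable to $e^{-4\eps n}$.

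Let $Y$ be the Taylor polynomial of $Z$ of degree $K$ at the centre of this cube. By Lemma \ref{thm:continuation}(2),
\begin{equation*}
  \|Z - Y\| + \|\partial_I Z - \partial_I Y\| = O\bigl( e^{(2K+1)\eps n - 4K\eps n} \bigr).
\end{equation*}
We fix $K$, depending only on the data, so that this is at most $r^q$. Then $\|{\wedge^q} \partial_I Z\| \le \|{\wedge^q} \partial_I Y\| + O(e^{q\eps n} r^q)$. Moreover, $\|Z\| \le e^{2\eps n} r$ implies $\|Y\| \le 2e^{2\eps n} r$.

The polynomial $Y$ takes values in a subspace of dimension $O(1)$. In orthonormal coordinates on this subspace, $\|{\wedge^q} \partial_I Y\|$ is at most a sum of $O(1)$ terms $|\det DY'|$, where $Y' \colon \R^q \to \R^q$ consists of $q$ coordinates of $Y$. By B\'ezout's theorem, a point has at most $K^q$ nonsingular preimages under $Y'$. The area formula gives
\begin{equation*}
  \int_{\{ |Y'| \le 2e^{2\eps n} r \}} |\det DY'| = O(e^{2q\eps n} r^q).
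\end{equation*}
Dividing by the volume of the cube and summing over $I$ proves the claim.

The set $\TT_m$ depends only on the cell. Lemma \ref{thm:count} and Markov's inequality show that, after increasing $C$, the probability that \eqref{eq:transversality} fails for given $m$ and $q$ is at most $e^{-\eps n}$. Sum over $m$ and $q$, apply the Borel--Cantelli lemma, and intersect over the countably many choices of data.
\end{proof}

\section{Dimension results}

The \emph{lower and upper local dimensions} of $\mu$ at $u$ are the lower and upper limits of $\log \mu(B(u,r)) / \log r$ as $r \downarrow 0$. For an invariant measure, we have $\mu(B(F(u),Lr)) \ge \mu(B(u,r))$. Thus neither local dimension increases along orbits, and both are almost everywhere constant when $\mu$ is ergodic. We include a proof of the known upper bound \cite{Ledrappier, Thieullen}.

\begin{lemma} \label{thm:upper}
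The upper local dimension of a compactly supported ergodic measure $\mu$ of $F_\omega$ is almost everywhere at most $\diml(\mu)$.
\end{lemma}

\begin{proof}
Let $\tau < 0$ and $\eps > 0$. Choose $T$, $n_0$, and a set of orbits of positive measure on which the backward version of \eqref{eq:birkhoff} holds for all $n \ge n_0$ in $T\N$. By Lemma \ref{thm:cover}, the positions of these orbits at time zero are covered by $O(e^{n(\Theta(\tau)+\eps)})$ sets of diameter $e^{\tau n}$. Hence a set of positive $\mu$-measure has upper Minkowski dimension at most $(\Theta(\tau)+\eps)/|\tau|$. The same bound follows for the upper local dimension. With $k$ as in \eqref{eq:KY}, take $\tau = \lambda_{k+1}$, or let $\tau \to -\infty$ if $\lambda_{k+1} = -\infty$. Then let $\eps \downarrow 0$.
\end{proof}

\begin{theorem} \label{thm:main}
Consider either model (R) or model (K), and let $g_0 \in C_b^\infty$ and $\kappa > 0$. For $\Prob$-almost every $\omega$, every compactly supported ergodic hyperbolic SRB measure $\mu$ of $F_\omega$ satisfies
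\begin{equation*}
  \lim_{r \downarrow 0} \frac{\log \mu(B(u,r))}{\log r} = \diml(\mu)
\end{equation*}
for $\mu$-almost every $u$.
\end{theorem}

\begin{proof}
Fix $\omega$ as in Theorem \ref{thm:transversality}, put $F = F_\omega$, and let $\mu$ be such a measure. By Lemma \ref{thm:upper}, it remains to bound the lower local dimension from below.

\emph{Step 1: Choice of data.} Choose $R$ with $\spt\mu \subset B_R$. Let $p$ be the number of positive exponents, and put $D = \diml(\mu)$ and $\bar q = \lceil D - p \rceil$. The exponents $\lambda_{p+1}, \ldots, \lambda_{p+\bar q}$ are finite. The numbers $s_i = \min\{ 1, D-p-i+1 \}$, for $1 \le i \le \bar q$, satisfy
\begin{equation} \label{eq:weights}
  0 < s_i \le 1, \qquad \sum_i s_i = D - p, \qquad h + \sum_i s_i \lambda_{p+i} \ge 0.
\end{equation}
Fix a rational $\chi$ with $0 < \chi < \min\{ \lambda_p, -\lambda_{p+1} \}$. Every $p$-dimensional subspace of $H$ projects injectively onto some $p$ coordinates. We may therefore choose $P$ so that $P|_{E^+}$ is invertible on a set of positive $\hmu$-measure.

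Let $\eps \in (0,\chi/10)$ and $h_0 \in (h+\eps, h+2\eps)$ be rational, and take $\PP$ from Lemma \ref{thm:partition}. Choose a rational $\gamma > 0$ so small that
\begin{equation} \label{eq:gamma}
  \sum_{i \le 2\gamma n} \binom ni (\#\PP)^i \le e^{\eps n}
\end{equation}
for large $n$. There are a constant $n_1$ and a set $\Sigma$ of orbits, with $\hmu(\Sigma) > 1 - \gamma/2$, on which Lemma \ref{thm:partition}(3) holds for all $n \ge n_1$ and
\begin{equation} \label{eq:sigma}
  \|\Pi_1\| \le n_1, \qquad \|(DF(u_0)|_E)^{-1}\| \le n_1.
\end{equation}
If $\bar q = 0$, all conditions involving $E$ or $\Pi$ are omitted.

Now choose $T$ large, and then $n_0$ large. We obtain a set $G$ with $\hmu(G) > 0$ such that the following hold for all $\bu \in G$ and all $n \ge n_0$ in $T\N$:
\begin{itemize}
\item estimates \eqref{eq:dichotomy} and \eqref{eq:singular}, and Lemma \ref{thm:partition}(1) and (2);
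\item the backward version of \eqref{eq:birkhoff} with $\tau = 0$, and its forward version with $\tau = \chi - 3\eps$;
\item $\|(P|_{E^+})^{-1}\| \le n_0$ and $\|\Pi_0\| \le n_0$ at $\bu$;
\item $\sigma^j \bu \in \Sigma$ for all but at most $\gamma n - 1$ integers $j \in [-n,-1]$.
\end{itemize}
For large $n \in T\N$, we use the objects of \S\ref{sec:transversality} for the cell containing $\omega$.

\emph{Step 2: Orbits in $G$ are admissible.} Condition (A1) holds because $\Theta(0) = h$. For (A2), take $Q = Q_{-n}$. The equation $\LL\zeta = ((f_j),\xi,\phi)$ has the unique solution $\zeta = \zeta^- + \zeta^+$ given by
\begin{align*}
  \zeta_j^- &= DF^{j+n}(u_{-n})\phi + \sum_{-n \le i < j} DF^{j-i-1}(u_{i+1}) Q_{i+1} f_i, \\
  \zeta_0^+ &= (P|_{E^+})^{-1} (\xi - P\zeta_0^-), \\
  \zeta_j^+ &= (DF^{|j|}(u_j)|_{E^+})^{-1} \zeta_0^+ - \sum_{j \le i < 0} (DF^{i+1-j}(u_j)|_{E^+})^{-1} (I - Q_{i+1}) f_i.
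\end{align*}
By \eqref{eq:dichotomy}, we have $\|\LL^{-1}\| = O(ne^{\eps n/2})$ in both norms. Thus each $\bu \in G$ is within $\delta$ of a member of $\YY$ on $[-n,0]$. Order $\YY$, and let $\ba(\bu)$ be the first such member.

\emph{Step 3: Most orbits are light.} Fix $m$ and $\bb' \in \YY$, and consider the orbits $\bu \in G$ with $\ba(\bu) \sim_m \bb'$. By Lemma \ref{thm:partition}(1), the itineraries of any two of them on $[-m,-1]$ differ in at most $2\gamma n$ places. By \eqref{eq:gamma} and Lemma \ref{thm:partition}(2), their total measure is at most $e^{-mh + 3\eps n}$. Summing over $\bb'$ gives
\begin{equation*}
  \int_G \#\{ \bb' : \bb' \sim_m \ba(\bu) \} \, d\hmu(\bu) \le e^{-mh + 3\eps n} \,\#\YY.
\end{equation*}
Since $h_0 < h + 2\eps$, the orbits for which $\ba(\bu)$ is not $m$-light have measure at most $e^{-\eps n}$. The series $\sum_n ne^{-\eps n}$ converges. Hence there is $G' \subset G$ of positive measure such that, for all sufficiently large $n$, the segment $\ba(\bu)$ is $m$-light for every $\bu \in G'$ and every $m \le n$.

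\emph{Step 4: The mass carried by a segment.} For $\ba \in \YY$ and $|\xi - Pa_0| \le 2\delta$, put
\begin{equation*}
  G(\ba,\xi) = \{ \bu \in G : \ba(\bu) = \ba \text{ and } |Pu_0 - \xi| \le 2r \}.
\end{equation*}
By Lemma \ref{thm:continuation}(3), the points $u_0$ of these orbits form a set of diameter at most $e^{2\eps n} r$. Apply Lemma \ref{thm:cover} to the times $0,\ldots,n$, with $\tau = \chi - 3\eps$. Since $\Theta(\tau) = h - p\tau$, we obtain at most $e^{nh + C\eps n} r^p$ subfamilies.

In each subfamily, the orbits are within $O(e^{-\eps n})$ of each other on $[0,n]$, and within $2\delta$ on $[-n,0]$. They therefore have the same itinerary on $[-n,n]$. Lemma \ref{thm:partition}(2) gives
\begin{equation} \label{eq:mass}
  \hmu(G(\ba,\xi)) \le e^{-nh + C\eps n} r^p.
\end{equation}

\emph{Step 5: Close pairs give large Jacobians.} Let $\bu,\bv \in G'$ and $\|u_0 - v_0\| \le r$. Put $\ba = \ba(\bu)$ and $\bb = \ba(\bv)$, and choose $\xi \in \frac rp \Z^p$ within $r$ of $Pu_0$. Then $(\bu,\bv) \in G(\ba,\xi) \times G(\bb,\xi)$.

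Call a time $j \in [-n,-1]$ \emph{free} if $\sigma^j \bv \in \Sigma$ and $\|v_j - u_i\| \ge \eta_n$ for all $i \in [-n,0]$. Let $m$ be the least positive integer for which $-m$ is free. If there is no free time, put $m = n$. At every time $-m < j < 0$ with $\sigma^j \bv \in \Sigma$, we have $\min_i \|b_j - a_i\| \le \eta_n + 2\delta \le 2\eta_n$. Hence $\bb$ is $m$-tied to $\ba$, and $(\ba,\bb,\xi) \in \TT_m$.

Let $q = q(m)$ be the number of $i \le \bar q$ for which $e^{m\lambda_{p+i}} \ge e^{6\eps n} r$. We claim that
\begin{equation} \label{eq:jacobian}
  J_q(\ba,\bb,\xi,\omega) \ge \prod_{i=1}^q e^{m\lambda_{p+i} - 2\eps n}.
\end{equation}
Write $z = z(\ba,\xi,\omega)$ and $z' = z(\bb,\xi,\omega)$. By Lemma \ref{thm:continuation}(3),
\begin{equation} \label{eq:shadow}
  \|z_j - u_j\| \le 4e^{\eps n}\rho_j, \qquad \|z'_j - v_j\| \le 4e^{\eps n}\rho_j.
\end{equation}
In particular, $\|Z(\omega)\| \le e^{2\eps n} r$. This proves the claim when $q = 0$.

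Suppose $q \ge 1$. Since $\lambda_{p+1} < -\chi$, we have $m < n$, so the time $-m$ is free. Apply Lemma \ref{thm:control} to $v_{-m}$. As the other points, take all $u_j$ with $-n \le j < 0$, and all $v_j$ with $-n \le j < 0$ and $j \ne -m$. The latter are far enough from $v_{-m}$ because $\sigma^{-m}\bv \in \Sigma$.

Let $e$ be a unit vector in the space $E$ at $\sigma^{-m}\bv$, and denote differentiation in the direction $Ve$ by a dot. We have
\begin{equation*}
  \LL_z \dot z = \bigl( (\partial F(z_j)Ve)_j, 0, 0 \bigr),
\end{equation*}
and similarly for $z'$. Since $\partial F(u_j)V = 0$, estimate \eqref{eq:shadow} gives $\|\partial F(z_j)Ve\| \le e^{2\eps n}\rho_j$. The weighted bound for $\LL_z^{-1}$ yields
\begin{equation} \label{eq:first}
  \|\dot z_0\| \le 2e^{3\eps n} r.
\end{equation}
The unweighted bound for $\LL_{z'}^{-1}$ gives $\|\dot z'_j\| \le e^{2\eps n}$. Using \eqref{eq:shadow} again, we obtain
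\begin{equation*}
  \dot z'_{j+1} = DF(v_j)\dot z'_j + \partial F(v_j)Ve + O(e^{3\eps n}\rho_j).
\end{equation*}
The middle term vanishes unless $j = -m$.

Iterate this identity from $-n$ to $0$, and apply the projection $\Pi_0$ of $\bv$. We have $\Pi_0 DF^{|j|}(v_j) = \Pi_0 DF^{|j|}(v_j) Q_j$. By \eqref{eq:dichotomy}, the initial value and all the errors thus contribute $O(e^{4\eps n} r)$. By Lemma \ref{thm:control} and \eqref{eq:sigma},
\begin{equation*}
  \Pi_{-m+1} \partial F(v_{-m})Ve = DF(v_{-m})Ue,
\end{equation*}
where $U \colon E \to E$ is linear and $\|U - I\| = o(1)$. Together with \eqref{eq:first}, this gives
\begin{equation*}
  \Pi_0 \, \partial Z(\omega) V|_E = DF^m(v_{-m})U + O(e^{4\eps n} r).
\end{equation*}
By \eqref{eq:singular} and the definition of $q$, the $i$th singular value of the right-hand side is at least $\frac14 e^{m\lambda_{p+i} - \eps n}$ for $i \le q$. Since $\|\Pi_0\| \|V\| \le e^{o(n)}$, estimate \eqref{eq:jacobian} follows.

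\emph{Step 6: Conclusion.} The definition of $q(m)$ and \eqref{eq:weights} give
\begin{equation*}
  \prod_{i=1}^{q(m)} re^{-m\lambda_{p+i}} \le e^{6\bar q\eps n} \prod_{i=1}^{\bar q} \min\{ 1, re^{-m\lambda_{p+i}} \} \le e^{6\bar q\eps n} r^{D-p} e^{mh}.
\end{equation*}
Here we used $\min\{1,t\} \le t^{s_i}$. By \eqref{eq:transversality} and \eqref{eq:jacobian}, the number of triples arising in Step 5 with a given $m$ is therefore at most
\begin{equation*}
  e^{(2n-m)h_0 + C\eps n} r^{-p} \cdot r^{D-p} e^{mh} \le e^{2nh + C\eps n} r^{D-2p},
\end{equation*}
where $C$ has been increased.

Let $\mu' \le \mu$ be the image of $\hmu|_{G'}$ under $\bu \mapsto u_0$. Multiplying the last bound by the square of \eqref{eq:mass} and summing over $m$, we find that
\begin{equation*}
  \int \mu'(B(u,r)) \, d\mu'(u) \le ne^{C\eps n} r^D, \qquad r = e^{-\chi n},
\end{equation*}
for all large $n \in T\N$. By the Borel--Cantelli lemma, $\mu'$-almost every $u$ satisfies $\mu'(B(u,r)) \le e^{C\eps n} r^D$ for all large such $n$.

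To return to $\mu$, let $X_n$ be the set of $u$ with $\mu'(B(u,r)) < e^{-\eps n}\mu(B(u,r/2))$. Take a maximal subset of $X_n$ whose points are more than $r$ apart. The closed balls of radius $r$ about these points cover $X_n$, and those of radius $r/2$ are disjoint. Hence $\mu'(X_n) \le e^{-\eps n}$, and $\mu'$-almost every point lies in only finitely many $X_n$.

The lower local dimension of $\mu$ is thus at least $D - C\eps/\chi$ on a set of positive measure, and hence almost everywhere. Neither $C$ nor $\chi$ depends on $\eps$. Letting $\eps \downarrow 0$ finishes the proof.
\end{proof}

\section{Remarks and examples}

We close with some equations covered by Theorem \ref{thm:main}, and with its limitations.

\begin{example} \label{ex:NS}
Let $d = N = 2$, and let $H$ have order $2$. Let $S$ be the projection onto divergence-free fields of mean zero, followed by the time-one map of the Navier--Stokes equations on $\T^2$. We allow any viscosity and any real analytic force of mean zero. The analyticity required in (K) is the theorem of Foias and Temam \cite{FT}. The other assumptions are the usual smoothing estimates for the equation and its linearizations. Theorem \ref{thm:main} therefore applies to the fluid that receives the impulse $g(x,u(x))$ at each integer time.

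One can also take $S = e^{A\Delta}$, where $A$ is any positive diagonal matrix. Model (K) is then a system of integrodifference equations with Gaussian kernels.
\end{example}

\begin{example}
Hyperbolic SRB measures occur on open sets of equations \eqref{eq:RD}. Let $N = 2$, and let $g_0(t,y)$ be a compactly supported periodic vector field whose period map has a Plykin attractor. For large $\nu$, the spatially constant functions form a normally attracting invariant subspace. The Plykin attractor is then a hyperbolic attractor of $F_{g_0}$, and it persists for small $\kappa$. Such attractors carry SRB measures \cite{LLL}. For nonuniformly hyperbolic examples in periodically forced parabolic equations, see \cite{LWY}.
\end{example}

\begin{remark}
(1) The boundedness of $g_0$ is only a convenience. A compactly supported invariant measure sees the nonlinearity on a bounded set. Applying the theorem to countably many cut-offs extends it to every smooth $g_0$, for measures compactly supported in the domain of the period map.

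(2) The theorem does not assert that an SRB measure exists. It also says nothing about a prescribed equation, such as the Navier--Stokes equations without kicks.
\end{remark}

\begin{question}
Does the formula hold for typical autonomous reaction--diffusion systems, and for SRB measures with zero exponents? Our proof does not cover these cases. It uses the time dependence of $g$ in Lemma \ref{thm:control}, and the absence of zero exponents in condition (A2).
\end{question}

\end{document}
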